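# Optimal inapproximability of nonnegative rank and deterministic communication complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every ε > 0, it is NP-hard to distinguish N×N zero-one matrices with deterministic communication complexity at most ε log N from those whose ones cannot be covered by fewer than N^(1−ε) rectangles. Hence nonnegative rank is NP-hard to approximate within a factor N^(1−ε), and deterministic communication complexity is NP-hard to approximate within any constant factor.

## 1. Introduction

The *nonnegative rank* $\operatorname{rank}_+M$ is the least number of nonnegative rank-one matrices that sum to $M$. Requiring their entries to lie in a subfield $\mathbb F\subseteq\mathbb R$ gives $\operatorname{rank}_{\mathbb F+}M$.

For a zero-one matrix $M$, let $\operatorname{rc}(M)$ and $\operatorname{bp}(M)$ be the least numbers of all-one rectangles that cover, respectively partition, its ones. Let $D(M)$ be its deterministic communication complexity: the number of bits that Alice, who knows $x$, and Bob, who knows $y$, must exchange in the worst case to determine $M(x,y)$. The following inequalities are standard:

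$$\operatorname{rc}(M)\le \operatorname{rank}_+M\le \operatorname{rank}_{\mathbb F+}M\le \operatorname{bp}(M)\le 2^{D(M)}. \tag{1}$$

Logarithms are to base 2, and matrices are given explicitly.

### Previous results

**Nonnegative rank.** Vavasis [18] proved that computing nonnegative rank is NP-hard. Shitov [15] gave a short proof, traced the result to Jiang and Ravikumar [11], and proved completeness for the existential theory of the reals [16]. Arora, Ge, Kannan and Moitra [1] showed that deciding $\operatorname{rank}_+M\le r$ in time $N^{o(r)}$ would refute the Exponential Time Hypothesis. These results concern exact computation.

**Communication complexity.** Yao [20] asked in 1979 how hard it is to compute $D(M)$. Kushilevitz and Weinreb [12] proved inapproximability under cryptographic assumptions. NP-hardness was proved recently by Hirahara, Ilango and Loff [9] and by Gaspers, He and Mackenzie [7].

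The strongest NP-hardness result I know of is in [7] and excludes every fixed *additive* error. That paper also excludes additive error $c\log N/\log\log N$, for small $c$, unless 3-SAT has randomized subexponential algorithms. It states that it does not establish hardness for any fixed multiplicative factor above one.

**Covers and partitions.** Chalermsook, Heydrich, Holm and Karrenbauer [3] used graph products to prove $N^{1-\varepsilon}$ inapproximability of $\operatorname{rc}$, and they state the same bound for $\operatorname{bp}$. We use neither statement. We explain below why the standard product argument for covers does not extend to $\operatorname{rank}_+$ or $D$.

### New results

**Theorem 1.** *For every fixed $\varepsilon>0$, there is a deterministic polynomial-time algorithm that maps a 3-CNF formula $\varphi$ to a symmetric $N\times N$ zero-one matrix $M$, with $N\ge2$ and $\operatorname{rank}M\le N^\varepsilon$, such that:*

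- *if $\varphi$ is satisfiable, then $D(M)\le\varepsilon\log N$;*
- *if $\varphi$ is unsatisfiable, then $\operatorname{rc}(M)\ge N^{1-\varepsilon}$.*

Thus all five quantities in (1) are at most $N^\varepsilon$ in the first case, and all are at least $N^{1-\varepsilon}$ in the second.

**Corollary 2.** *Fix $C\ge1$ and $0<\varepsilon<1$. Unless P = NP, none of the following can be done in polynomial time for $N\times N$ zero-one matrices $M$.*

1. *Compute a number between $\operatorname{rank}_+M$ and $N^{1-\varepsilon}(\operatorname{rank}_+M)^C$. The same holds over every subfield of $\mathbb R$.*
2. *Compute a number between $D(M)$ and $C\cdot D(M)+(1-\varepsilon)\log N$.*
3. *Given $r$, find nonnegative rational matrices $U,W$ of inner dimension at most $N^{1-\varepsilon}r^C$ such that $\|M-UW\|$ is within any finite factor of the optimal error for nonnegative factorizations of inner dimension $r$.*

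*Proof.* Apply Theorem 1 with a parameter $\varepsilon'<\varepsilon/(C+1)$. In parts 1 and 2, the possible outputs for satisfiable and unsatisfiable formulas lie in disjoint intervals. In part 3, take $r=\lfloor N^{\varepsilon'}\rfloor$. For a satisfiable formula the optimal error is zero, so $UW=M$. For an unsatisfiable formula, $UW=M$ is impossible. ∎

The exponent in part 1 is optimal, since factor $N$ is trivial. Part 2 excludes two-sided additive error $(\frac12-\varepsilon)\log N$. This is also optimal, since always answering $\frac12\log N$ has error at most $\frac12\log N+2$.

### The idea

For a graph $G$, let $M_G$ have zeros on the edges and ones elsewhere, including the diagonal. Write $\chi(G)$ for the chromatic number and $\alpha(G)$ for the independence number. The diagonal entries in an all-one rectangle form an independent set, so

$$\operatorname{rc}(M_G)\ge |V(G)|/\alpha(G). \tag{2}$$

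A coloring of $G$ covers the diagonal by $\chi(G)$ rectangles. The difficulty is the cost of the other ones. Shitov [15] turns each of them into a free variable, using a gadget that adds four to the nonnegative rank. This overhead swamps the gap in $\chi(G)$.

For covers, lexicographic powers of $G$ make the overhead negligible. For sums they do not. If $G$ has $n$ vertices and at least one edge, the matrix of its $k$-th lexicographic power satisfies
$$M_k=I\otimes M_G+(M_{k-1}-I)\otimes J,$$
where $J$ is the $n\times n$ all-one matrix. So $M_k$ has rank at least $2n^{k-1}-n^{k-1}=n^{k-1}$, whatever $\chi(G)$ is.

We use the coloring as a *hint*. Alice and Bob hold tuples of vertices. Wherever their vertices are equal or adjacent, comparing colors reveals which is the case. We build a function whose zeros have short, mutually exclusive certificates. The colors single out the only certificate that could be valid, and the players check it directly. The function itself is defined without reference to a coloring.

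Sections 3–5 supply the ingredients. Section 6 combines them into a first gap, and Section 7 amplifies it.

## 2. Conventions and quoted results

Graphs are simple, and $\sim$ denotes adjacency. A *reduction* is a deterministic polynomial-time map defined on 3-CNF formulas. The *yes case* and *no case* refer to satisfiable and unsatisfiable formulas.

Besides textbook facts, we use two results. The first is the gap form of Zuckerman's theorem on chromatic number [22], which derandomizes the theorem of Feige and Kilian [5].

**Fact A.** *For every $\rho>0$, there is a reduction to $n$-vertex graphs with $\chi\le n^\rho$ in the yes case and $\alpha\le n^\rho$ in the no case.*

We may assume that $n$ exceeds any given constant: a smaller instance can be decided directly and replaced by a large edgeless or complete graph. Accordingly, all graphs below are taken to be sufficiently large in terms of the fixed parameters.

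**Fact B.** *If $p$ is prime and $m\le p^{1.9}$, then at most $m$ points and at most $m$ lines in $\mathbb F_p^2$ have $O(m^{1.48})$ incidences, with an absolute implied constant.*

Indeed, Stevens and de Zeeuw [17] prove the bound $O(m^{22/15})$ for $m\ll p^{15/11}$, which covers $m\le p^{1.3}$. Vinh's bound $m^2/p+m\sqrt p$ [19] covers $p^{1.3}\le m\le p^{1.9}$.

## 3. Adjacency in several coordinates at once

Let $G$ have vertex set $V$. Two tuples $x,y\in V^j$ are *fully adjacent* if $x_a\sim y_a$ for every $a$. A family of tuples is *scattered* if any two distinct members differ in every coordinate. Let $\alpha_t(G)$ be the largest size of a scattered family in $V^j$, for any $1\le j\le t$, that has no fully adjacent pair.

**Lemma 3.** *For every integer $t\ge1$ and every $\delta>0$, there is a reduction to $n$-vertex graphs $G$ with $\chi(G)\le n^\delta$ in the yes case and $\alpha_t(G)\le n^\delta$ in the no case.*

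We first record a splitting argument of the kind used by Zhu [21]. A *line in direction $a$* in $V^j$ is obtained by fixing all coordinates except the $a$-th. We identify it with $V$.

**Claim.** *In any graph, if $U\subseteq V^j$ has no fully adjacent pair, then $U=U_1\cup\dots\cup U_j$, where $U_a$ meets each line in direction $a$ in an independent set.*

*Proof.* The case $j=1$ is immediate. For $j>1$, let $U_1$ consist of those $(v,w)\in U\subseteq V\times V^{j-1}$ for which no $v'\sim v$ satisfies $(v',w)\in U$. This set has the required property in direction 1.

For fixed $v$, the set $\{w:(v,w)\in U\setminus U_1\}$ has no fully adjacent pair. Indeed, suppose $w,w'$ were such a pair, and choose $v'\sim v$ with $(v',w)\in U$. Then $(v',w)$ and $(v,w')$ would be fully adjacent. Apply induction to each of these sets and take unions over $v$. ∎

*Proof of Lemma 3.* Put $d=\lceil(t+1)/\delta\rceil$ and $\ell=2td$. Apply Fact A with $\rho=1/(2\ell)$. By Bertrand's postulate, we can keep a prime number $q$ of the vertices, at least half of them. Call the induced subgraph $G_0$ and identify its vertex set with $\mathbb F_q$. Since $(2q)^\rho\le q^{1/\ell}$, we have $\chi(G_0)\le q^{1/\ell}$ in the yes case and $\alpha(G_0)\le q^{1/\ell}$ in the no case.

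The vertices of $G$ are the $n=q^d$ polynomials over $\mathbb F_q$ of degree less than $d$. Join $f$ and $g$ if $f(i)\sim g(i)$ in $G_0$ for some $i\in[\ell]$. Here $q>\ell$, so the evaluation points are distinct.

In the yes case, color $f$ by the colors of $f(1),\dots,f(\ell)$. This gives $\chi(G)\le q\le n^\delta$.

In the no case, let $S\subseteq V(G)^j$, with $j\le t$, be scattered and have no fully adjacent pair. For $I=(i_1,\dots,i_j)\in[\ell]^j$, put
$$x^I=(x_1(i_1),\dots,x_j(i_j)),\qquad U^I=\{x^I:x\in S\}.$$
The set $U^I$ has no fully adjacent pair with respect to $G_0$. Split it into sets $U^I_a$ by the Claim. We count triples $(x,I,a)$ with $x\in S$ and $x^I\in U_a^I$. There are at least $\ell^j|S|$ of them.

Fix $a$ and the indices $i_c$ for $c\ne a$. Partition $S$ into at most $q^{j-1}$ classes according to the values $x_c(i_c)$, $c\ne a$. For each class there are independent sets $W_1,\dots,W_\ell$ of $G_0$ such that, for $x$ in that class and $i_a=i$,
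$$x^I\in U_a^I\iff x_a(i)\in W_i.$$

Call $x$ *exceptional* if this holds for at least $d$ values of $i$. The polynomial $x_a$ is determined by $d$ of its values, and it determines $x$ because $S$ is scattered. So each class has at most $(\ell q^{1/\ell})^d\le\ell^dq$ exceptional members.

An exceptional member contributes at most $\ell$ triples, and any other member contributes fewer than $d$. Summing over $a$ and the fixed indices gives
$$\ell^j|S|\le j\ell^{j-1}\bigl(d|S|+\ell^{d+1}q^j\bigr).$$
Since $jd/\ell\le\frac12$, we obtain $|S|\le2t\ell^dq^t\le q^{t+1}\le n^\delta$. ∎

## 4. Short, mutually exclusive certificates

We need an unambiguous DNF of small width for which every certificate of the all-zero input is large. Separations of this kind are due to Göös [8], to Balodis, Ben-David, Göös, Jain and Kothari [2], and in optimal form to Pabbaraju [13]. The construction below is modeled on Pabbaraju's. It is especially simple because its size may be any constant.

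**Lemma 4.** *For every $\theta>0$, there are an integer $s$ and a family of pairs $(P_\tau,S_\tau)$, with $\varnothing\ne P_\tau\subseteq S_\tau\subseteq[s]$, such that:*

- *(a) $|S_\tau|\le\theta s$ for every $\tau$;*
- *(b) for each $Z\subseteq[s]$, at most one $\tau$ has $Z\cap S_\tau=P_\tau$;*
- *(c) every $B\subseteq[s]$ with $|B|\le s/2$ is disjoint from some $P_\tau$.*

We call the indices $\tau$ *terms*, and say that $Z$ *satisfies* $\tau$ if $Z\cap S_\tau=P_\tau$.

*Proof.* Choose an even integer $u\ge3/\theta$. Let $\Pi$ be the set of all linear orders on $[u]$. The ground set is $\Pi\times[u]$, so $s=u\cdot u!$. Call each set $\{\pi\}\times[u]$ a *bucket*. For nonempty $Q\subseteq[u]$, let $r_\pi(Q)$ be the position of the first element of $Q$ in the order $\pi$.

There is one term $\tau=(\pi,Q)$ for each $\pi\in\Pi$ and each $Q\subseteq[u]$ of size $u/2$. Put $P_\tau=\{\pi\}\times Q$. The set $S_\tau$ consists of the bucket $\{\pi\}\times[u]$ together with, for each $\pi'\ne\pi$, the set
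$$\{\pi'\}\times\{\text{the first }r_{\pi'}(Q)\text{ elements of }[u]\text{ in the order }\pi\}.$$

(a) The average of $r_{\pi'}(Q)$ over all $\pi'\in\Pi$ is $(u+1)/(u/2+1)<2$. Hence $|S_\tau|\le u+2\cdot u!\le3s/u\le\theta s$.

(b) Consider distinct terms $\tau=(\pi,Q)$ and $\tau'=(\pi',Q')$. If $\pi=\pi'$, they prescribe different intersections with the same bucket. Otherwise, assume by symmetry that $r_{\pi'}(Q)\ge r_\pi(Q')$. Let $a$ be the first element of $Q'$ in the order $\pi$. Then $(\pi',a)$ lies in both $S_\tau\setminus P_\tau$ and $P_{\tau'}$. So no set satisfies both terms.

(c) Some bucket contains at most $u/2$ elements of $B$. Choose $P_\tau$ among its other elements. ∎

## 5. Equality patterns in large families

Given $s$, put
$$b=5s^2,\qquad T=[s]\times[b]\times\{0,1\},\qquad t=|T|=2sb.$$
The $i$-th *block* is $T_i=\{i\}\times[b]\times\{0,1\}$. For $B\subseteq[s]$, write $T_B=\bigcup_{i\in B}T_i$. For $F\subseteq T$, define
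$$Z(F)=\{i\in[s]: b\le|F\cap T_i|<2b\}.$$
So $Z(F)$ records the blocks of which $F$ contains at least half, but not all.

Let $|V|=n\ge2$, and let $A\subseteq V^T$ be nonempty. The *closure* of $E\subseteq T$ is
$$\operatorname{cl}_A(E)=\{e\in T:\text{any two members of }A\text{ that agree on }E\text{ also agree at }e\}.$$

The next lemma shows that, in a large family, closures can be steered to give any prescribed value of $Z$ that avoids a small set of blocks.

**Lemma 5.** *If $|A|\ge n^{15t/16}$, there is a set $B\subseteq[s]$ with $|B|\le s/2$ such that every $P\subseteq[s]\setminus B$ equals $Z(\operatorname{cl}_A(E))$ for some $E\subseteq T$.*

*Proof.* Let $Y$ be uniform on $A$. Write $h(E)$ for the Shannon entropy, to base $n$, of $(Y_e)_{e\in E}$. Put $h(E'\mid E)=h(E'\cup E)-h(E)$. Each coordinate has entropy at most 1, and $e\in\operatorname{cl}_A(E)$ exactly when $h(\{e\}\mid E)=0$.

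The deficiency $\Delta(E)=|E|-h(E)$ is nonnegative and nondecreasing in $E$. Hence $\Delta(E)\le\Delta(T)\le t/16=sb/8$.

*Step 1: choosing $B$.* Form a random set $R\subseteq T$ by choosing one element from each pair $\{(i,a,0),(i,a,1)\}$, uniformly and independently. Put
$$\Phi(B)=\mathbb E_R\,\Delta(T_B\cup R).$$
Choose $B$ to maximize $\Phi(B)-b|B|/4$. Comparison with the empty set gives $b|B|/4\le sb/8$, so $|B|\le s/2$.

*Step 2: the other blocks keep their entropy on average.* For $i\notin B$, put
$$R_i=R\cap T_i,\qquad \bar R_i=T_i\setminus R,\qquad C_i=T_B\cup(R\setminus T_i).$$
By the choice of $B$,
$$b-\mathbb E\,h(\bar R_i\mid C_i\cup R_i)=\Phi(B\cup\{i\})-\Phi(B)\le b/4.$$
The pairs $(R_i,C_i)$ and $(\bar R_i,C_i)$ have the same distribution. Therefore
$$\mathbb E\,h(R_i\mid C_i)=\mathbb E\,h(\bar R_i\mid C_i)\ge\mathbb E\,h(\bar R_i\mid C_i\cup R_i)\ge3b/4.$$
By the chain rule, $g_i:=h(T_i\mid C_i)$ has expectation at least $3b/2$.

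*Step 3: they do so simultaneously.* The number $g_i$ is a function of the $sb$ independent choices defining $R$. Changing one choice replaces at most one element of $C_i$ by another. This changes $g_i$ by at most 1, because both values lie in $[\gamma-1,\gamma]$, where $\gamma$ is the conditional entropy with neither element included.

The Efron–Stein inequality gives $\operatorname{Var}g_i\le sb$. By Chebyshev's inequality,
$$\Pr[g_i\le b]\le 4s/b<1/s.$$
So we can fix $R$ such that $g_i>b$ for every $i\notin B$.

*Step 4: choosing $E$.* Given $P\subseteq[s]\setminus B$, let $E=T_B\cup\bigcup_{i\in P}R_i$ and $F=\operatorname{cl}_A(E)$.

- If $i\in B$, then $T_i\subseteq F$, so $i\notin Z(F)$.
- If $i\in P$, then $R_i\subseteq F$, so $|F\cap T_i|\ge b$. Also $E\subseteq C_i\cup R_i$, so $h(T_i\mid E)\ge g_i-b>0$. Thus $T_i\not\subseteq F$, and $i\in Z(F)$.
- If $i\notin B\cup P$, then $E\subseteq C_i$, so $b<g_i\le h(T_i\mid E)\le|T_i\setminus F|$. Thus $|F\cap T_i|<b$, and $i\notin Z(F)$.

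Hence $Z(F)=P$. ∎

We also need closures to occur as exact agreement sets of many tuples. The following is a variant of Füredi's delta-system lemma [6], with a loss polynomial in $m$.

**Lemma 6.** *For every integer $m\ge1$, every nonempty $A\subseteq V^T$ has a subfamily $A'$ of size at least $|A|/(tm)^{t2^t}$ with the following property. Whenever $F=\operatorname{cl}_{A'}(E)\ne T$, there are $m+1$ members of $A'$ that all agree on $F$ and pairwise differ at every coordinate outside $F$.*

*Proof.* Start with $A'=A$, and suppose that the property fails for some $E$, with closure $F$. Partition $A'$ into classes according to the values on $E$. Members of a class agree on $F$.

In each class, choose a maximal list $x^1,\dots,x^r$ of members that pairwise differ at every coordinate outside $F$. Then $r\le m$. By maximality, and since $F\ne T$, every member $x$ of the class satisfies $x_e=x^a_e$ for some $a\le r$ and some $e\notin F$. Label $x$ with one such pair $(a,e)$.

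Keep only the members of $A'$ that carry the most common label $(a,e)$. This retains at least a $1/(tm)$ fraction. Any two retained members that agree on $E$ also agree at $e$, so $e$ has entered the closure of $E$.

Passing to a subfamily never shrinks a closure. There are only $t2^t$ pairs $(E,e)$, so the process stops after at most $t2^t$ steps. ∎

## 6. The basic reduction

For $0<a<1$, let $\mathrm{Gap}(a)$ be the following statement.

> For every $\eta>0$, there is a reduction to $N$-vertex graphs $\Gamma$ such that $\operatorname{rank}M_\Gamma\le N^\eta$ always, $D(M_\Gamma)\le\eta\log N$ in the yes case, and $\alpha(\Gamma)\le N^a$ in the no case.

**Proposition 7.** $\mathrm{Gap}(0.94)$ *holds.*

*Proof.* Apply Lemma 4 with $\theta=\eta/3$, and define $b,T,t$ from the resulting $s$ as in Section 5. Apply Lemma 3 with this $t$ and with
$$\delta=\min\{\eta/3,\ 2^{-t}/500\}.$$
This gives a graph $G$ on a set $V$ of $n$ vertices. The parameters $s,b,t,\delta$ and the number of terms depend only on $\eta$.

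**Construction.** The vertex set of $\Gamma$ is $V^T$, so $N=n^t$. For $x,y\in V^T$, write $\operatorname{Eq}(x,y)=\{e:x_e=y_e\}$. Join $x$ and $y$ if, for some term $\tau$, both of the following hold:

- (i) $Z(\operatorname{Eq}(x,y))$ satisfies $\tau$;
- (ii) for every $e\in T_{S_\tau}$, either $x_e=y_e$ or $x_e\sim y_e$ in $G$.

This relation is symmetric. It has no loops, because $Z(T)=\varnothing$ and every $P_\tau$ is nonempty. The graph can be constructed in polynomial time.

For fixed $\tau$, conditions (i) and (ii) involve only the coordinates in $T_{S_\tau}$. By Lemma 4(a), there are at most $\eta t/3$ of these.

**Rank.** By Lemma 4(b), each edge has exactly one witnessing term. So the adjacency matrix is a sum of $O(1)$ matrices, one per term, each with at most $n^{\eta t/3}$ distinct rows. Hence $\operatorname{rank}M_\Gamma\le1+O(N^{\eta/3})\le N^\eta$.

**Yes case.** Fix a proper coloring $\sigma$ of $G$ with at most $n^\delta$ colors. Alice holds $x$ and Bob holds $y$. They use this protocol.

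1. Alice sends $\sigma(x_e)$ for every $e\in T$.
2. Bob computes $\widetilde F=\{e:\sigma(x_e)=\sigma(y_e)\}$. If $Z(\widetilde F)$ satisfies no term, he announces "non-edge". Otherwise he names the unique term $\tau$ that it satisfies.
3. Alice sends $x_e$ for every $e\in T_{S_\tau}$.
4. Bob announces "edge" if (i) and (ii) hold for $\tau$, and "non-edge" otherwise.

An announcement of "edge" is always correct. Conversely, suppose that $xy$ is an edge witnessed by $\tau$. By (ii) and the properness of $\sigma$, the sets $\widetilde F$ and $\operatorname{Eq}(x,y)$ coincide on $T_{S_\tau}$. So $Z(\widetilde F)$ satisfies $\tau$. Bob therefore names this term, and his check succeeds.

The protocol uses at most
$$\delta t\log n+(\eta/3)\,t\log n+O(1)\le\eta\log N$$
bits.

**No case.** Let $A\subseteq V^T$ have more than $N^{0.94}$ members. We show that it contains an edge. Apply Lemma 6 with $m=\lfloor n^\delta\rfloor$. Since
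$$(tm)^{t2^t}=O(N^{\delta2^t})=O(N^{0.002}),$$
the resulting family $A'$ has size at least $N^{0.9375}=n^{15t/16}$.

Apply Lemma 5 to $A'$ to obtain $B$. By Lemma 4(c), some term $\tau$ has $P_\tau\cap B=\varnothing$. So there is a closure $F=\operatorname{cl}_{A'}(E)$ with $Z(F)=P_\tau$. In particular, $F\ne T$.

By Lemma 6, there are $m+1$ members of $A'$ that agree on $F$ and whose restrictions to $T\setminus F$ form a scattered family of size $m+1$. We have $m+1>n^\delta\ge\alpha_t(G)$. Therefore two of these members, $x$ and $y$, satisfy $x_e\sim y_e$ for every $e\notin F$.

Now $\operatorname{Eq}(x,y)=F$, so (i) holds for $\tau$. At every coordinate the two vertices are equal or adjacent, so (ii) holds as well. Thus $xy$ is an edge, and $\alpha(\Gamma)\le N^{0.94}$. ∎

## 7. Amplification

The exponent $0.94$ does not depend on $\eta$. We can therefore afford to multiply the communication cost by any constant while lowering this exponent. We do so with the point–line condenser of Zuckerman [22].

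**Lemma 8.** *For $0<a\le0.94$, $\mathrm{Gap}(a)$ implies $\mathrm{Gap}(0.99a)$.*

*Proof.* Given $\eta$, apply $\mathrm{Gap}(a)$ with $\eta/2$ to obtain a graph $\Gamma$ on $N$ vertices. Choose a prime $p$ with $\sqrt N/2\le p\le\sqrt N$. Identify any $p^2$ vertices of $\Gamma$ with $\mathbb F_p^2$. Define $\lambda,\mu:\mathbb F_p^3\to\mathbb F_p^2$ by
$$\lambda(x,y,z)=(x,z),\qquad \mu(x,y,z)=(y,xy+z).$$

The graph $\Gamma'$ has vertex set $\mathbb F_p^3$, of size $N'=p^3\ge N$. Join $w$ and $w'$ if $\lambda(w)\sim\lambda(w')$ or $\mu(w)\sim\mu(w')$ in $\Gamma$. Then
$$M_{\Gamma'}(w,w')=M_\Gamma(\lambda(w),\lambda(w'))\cdot M_\Gamma(\mu(w),\mu(w')).$$
Rank is submultiplicative under entrywise products, so $\operatorname{rank}M_{\Gamma'}\le N^\eta\le(N')^\eta$. In the yes case, running the protocol twice gives $D(M_{\Gamma'})\le\eta\log N'$.

In the no case, let $A$ be independent in $\Gamma'$. Then $\lambda(A)$ and $\mu(A)$ are independent in $\Gamma$. Each has size at most
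$$N^a\le4p^{2a}\le p^{1.9}.$$
Regard $(x,z)\in\lambda(A)$ as the line with slope $x$ and intercept $z$, and regard $\mu(A)$ as a set of points. For each $w\in A$, the point $\mu(w)$ lies on the line $\lambda(w)$, and this incident pair determines $w$. Fact B gives
$$|A|=O(p^{2.96a})\le p^{2.97a}=(N')^{0.99a}.$$
This proves the lemma. ∎

*Proof of Theorem 1.* Start from Proposition 7 and apply Lemma 8 a constant number of times to obtain $\mathrm{Gap}(a)$ for some $a\le\varepsilon$. Take $\eta=\varepsilon$ and output $M=M_\Gamma$. The rank bound and the yes case are part of $\mathrm{Gap}(a)$. In the no case, (2) gives
$$\operatorname{rc}(M)\ge N/\alpha(\Gamma)\ge N^{1-\varepsilon}.$$
This proves the theorem. ∎

**Remarks.** Graphs on tuples defined by equality patterns were used to separate rank from covering and coloring by Razborov [14] and by Huang and Sudakov [10]. When $G$ is complete, the graph of Section 6 is of that type.

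Cohen and Rothblum [4] asked whether nonnegative rank depends on the field, and it does [15]. The hardness proved here is unaffected by the field: the small factorizations have zero-one entries, and the lower bound uses only the zero pattern. The proof does not address positive semidefinite rank, or the extension complexity of a single polytope given by its vertices and facets.
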